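# Regular maps between spheres and Real cobordism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous map between spheres is homotopic to a regular real algebraic map, and that regular maps are dense among smooth ones. This answers a question open since the 1980s. We deduce it from a general criterion: a smooth map from a compact nonsingular real algebraic variety to a smooth projective rational one can be approximated by regular maps if and only if the Real cobordism class of its graph is algebraic. An analogous criterion decides which smooth submanifolds can be approximated by nonsingular algebraic subsets.

## 1. Introduction

Baird and Ramras [BR] proved that every continuous map from a closed manifold to a real algebraic set is homotopic to a smooth map. They point out that the corresponding question for *regular* maps has a negative answer in general. We determine the exact obstruction for rational targets, and show that it vanishes for maps between spheres.

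Varieties are reduced quasi-projective schemes over $\mathbb R$. A map $X(\mathbb R)\to Y(\mathbb R)$ is *regular* if it is given by a rational map defined at every real point. For the unit spheres, this means that its coordinates are quotients of polynomials with nowhere vanishing denominators.

**Theorem A.** *For all $n,k\ge1$, regular maps are dense in $C^\infty(S^n,S^k)$. In particular, every continuous map $S^n\to S^k$ is homotopic to a regular map.*

This is the sphere case of Conjecture I of Bochnak and Kucharz [BK4]. The best previous results were the following.

- Bochnak and Kucharz settled $k=1,2,4$ [BK1]. They later proved that a map to a homogeneous space can be approximated by regular maps once it is homotopic to one, and deduced the case $n=k$ [BK4].
- Banecki [Ba1] settled $k=3,7$ and completed the range $n\le k+5$. He also treated $2\pi_n(S^k)$ for odd $k$ and, for each value of $n-k$, an arithmetic progression of values of $k$. The general problem is recorded as open in [Ba2].

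Denominators are necessary, since polynomial maps $S^n\to S^k$ are constant for $n\ge 2k$ [W]. The source also matters: all regular maps $S^1\times S^1\to S^2$ are null-homotopic [BK2].

Throughout, $X$ is a smooth irreducible projective variety of dimension $n\geq1$, and $M=X(\mathbb R)$ is nonempty. Every compact nonsingular irreducible real algebraic set of positive dimension has this form. The group $C_2$ acts on complex points by conjugation, and $\rho=1+\sigma$ denotes its representation $\mathbb C$. Let $M\mathbb R$ be Landweber's Real cobordism spectrum, and put
$$E^i(P)=M\mathbb R^{i\rho}(P)$$
for a $C_2$-space $P$.

Let $Y$ be smooth, irreducible and projective, of dimension $m$. A class in $E^*(M\times Y(\mathbb C))$ is *algebraic* if it is an integer combination of restrictions of the Gysin classes of morphisms $A\to X\times Y$, with $A$ smooth and projective. A continuous map $f:M\to Y(\mathbb R)$ has a graph class
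$$[\Gamma_f]=(f\times\mathrm{id})^*[\Delta_Y]\in E^m(M\times Y(\mathbb C)),$$
where $\Delta_Y$ is the diagonal.

**Theorem B.** *Suppose that $Y$ is rational over $\mathbb R$. For a $C^\infty$ map $f:M\to Y(\mathbb R)$, the following are equivalent:*

1. *$f$ is a $C^\infty$ limit of regular maps;*
2. *$f$ is homotopic to a regular map;*
3. *$[\Gamma_f]$ is algebraic.*

In particular, approximability depends only on the *stable* homotopy class of $f$. Earlier complete criteria concerned special targets, such as Grassmannians [BCR, Ch. 13], or one-dimensional sources [BK3].

A closed submanifold $Z\subset M$ of codimension $c$, with normal bundle $N$, has a class $[Z]\in E^c(M)$. It is the pullback of the Thom class along $M\to\mathrm{Th}(N)\to\mathrm{Th}(N\otimes\mathbb C)$.

**Theorem C.** *A closed $C^\infty$ submanifold $Z\subset M$ of codimension $c\ge1$ can be $C^\infty$ approximated by nonsingular algebraic subsets of $M$ if and only if $[Z]$ is algebraic.*

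Benoist [Be] obtained a criterion in unoriented bordism when $2\dim Z<n$, and showed that it can fail outside that range. Banecki [Ba3] proved that compact submanifolds of $\mathbb R^n$ can always be approximated. In [Ba2] he introduced obstructions to both problems from Real-oriented cohomology theories, and computed some of them in $K$-theory. The main content of Theorems B and C is that our conditions are sufficient, in all dimensions. We do not settle Conjecture I of [BK4] for arbitrary homogeneous spaces.

**Method.** We construct a multivalued algebraic map with one branch close to $f$, while all its other branches, real or complex, avoid a given divisor of $Y$ (§§3–4). A weighted trace then extracts the distinguished branch as a regular map (§5). Section 6 verifies the criterion for spheres.

Changing one equation at a time in §3 is modelled on the Gromov–Eliashberg removal of singularities [G1, §2.1]. The link between finite correspondences and cobordism is suggested by Voevodsky's framed correspondences and by [EHKSY]. Lemma 5.1 is Gromov's localization trick for sprays [G2].

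## 2. Cobordism classes and indices

### 2.1. Cobordism

The $C_2$-spectrum $M\mathbb R$ is built from the Thom spaces of the tautological bundles on complex Grassmannians. Its underlying spectrum is $MU$ and its geometric fixed points are $MO$. Complex vector bundles with a compatible conjugation have Thom classes in $E^*$ [HK]. Hence there are Gysin maps, which are functorial and satisfy the projection formula and transverse base change.

On smooth varieties, $V\mapsto E^*(V(\mathbb C))$ is an oriented cohomology theory. By the universal property of algebraic cobordism $\Omega^*$ [LM], there is a map $\Omega^*(V)\to E^*(V(\mathbb C))$ compatible with pullbacks and projective pushforwards. We also use these results of [LM]:

- $\Omega^*(\operatorname{Spec}\mathbb R)$ is the Lazard ring $\mathbb L$;
- $\Omega^*(V)\otimes_{\mathbb L}\mathbb Z=CH^*(V)$;
- restriction to an open subset is surjective on $\Omega^*$.

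The algebraic classes are the image of $\Omega^*(X\times Y)$. They are therefore also the image of $\Omega^*(U\times Y)$, for any Zariski open $U\subset X$ containing $M$.

### 2.2. Sheets

Let $V$ be a smooth variety. A *sheet* is a compact submanifold $\Gamma\subset M\times V(\mathbb R)$ on which the projection to $M$ is an embedding. In other words, it is the graph of a smooth map from a closed submanifold of $M$ to $V(\mathbb R)$.

Let $N$ be its normal bundle, of rank $q$. The map $TV(\mathbb R)|_\Gamma\to N$ is injective. So the normal bundle $N\oplus i\,TV(\mathbb R)|_\Gamma$ of $\Gamma$ in $M\times V(\mathbb C)$ embeds in $N\otimes\mathbb C$. Collapsing onto a tubular neighbourhood and pulling back the Thom class of $N\otimes\mathbb C$ gives a compactly supported class
$$[\Gamma]\in E^q_c(M\times V(\mathbb C)).$$
It is invariant under isotopies of sheets. The classes $[\Gamma_f]$ and $[Z]$ are special cases.

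If $\Gamma$ is real analytic, its complexification is a closed complex submanifold of $\mathcal U\times V(\mathbb C)$, for a small invariant neighbourhood $\mathcal U$ of $M$ in $X(\mathbb C)$. Linearizing along $\Gamma$ shows that $[\Gamma]$ is the restriction of the Gysin class of this complexification. Let $p:V\to Y$ be a smooth morphism, and let $p_*$ denote integration along its fibres. Functoriality of Gysin maps gives, for analytic sheets,
$$p_*[\Gamma]=[(\mathrm{id}\times p)(\Gamma)].\tag{2.1}$$

### 2.3. Indices

Let $\pi_c^{q\rho}$ denote compactly supported equivariant stable cohomotopy. Let $\varphi:P\to\mathbb C^q$ be an equivariant continuous map on a locally compact $C_2$-space. Let $K$ be a compact invariant subset of its zero set that is open in the zero set.

Choose a relatively compact invariant neighbourhood $O$ of $K$ whose closure contains no other zeros. The map $(\overline O,\partial O)\to(\mathbb C^q,\mathbb C^q\setminus0)$ defines a class in $\pi_c^{q\rho}(O)$. Its image is the *index*
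$$\operatorname{ind}(\varphi,K)\in\pi_c^{q\rho}(P).$$
The index is additive in $K$, commutes with restriction to closed invariant subsets, and is invariant under homotopies without zeros on $\partial O$.

## 3. Removing unwanted zeros

Let $\mathcal R$ be the ring of regular functions on $M$. It is a localization of the coordinate ring of an affine open $U\supset M$, and its maximal ideals are the points of $M$. Fix $\nu\ge1$, and let $\mathcal S\supset\mathcal R$ be the ring of semialgebraic $C^\nu$ functions on $M$. We use standard semialgebraic geometry from [BCR].

Let $W\subset\mathbb A^N$ be a smooth closed subvariety of pure dimension, and let $H\subset W$ be Zariski closed. Fix an integer $q$ with
$$q\ge\dim W,\qquad q>\dim H,\qquad q\ge n+5.$$
Put $P=M\times H(\mathbb C)$. Elements of $\mathcal R[W]=\mathcal R\otimes\mathcal O(W)$ and of $\mathcal S[W]=\mathcal S\otimes\mathcal O(W)$ define equivariant complex functions on $M\times W(\mathbb C)$. Degrees refer to the coordinates $w$ of $\mathbb A^N$.

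For a closed subscheme $C\subset\operatorname{Spec}\mathcal R[W]$, write $I_C$ for its ideal and $|C|$ for its set of points in $M\times W(\mathbb C)$. For $s\in\mathcal R[W]^q$, write $W_s$ for the subscheme $s=0$.

### 3.1. Framings and monic systems

A *framed sheet* $(\Gamma,\tau)$ is a sheet of codimension $q$ in $M\times W(\mathbb R)$, together with $\tau\in\mathcal R[W]^q$ that vanishes on $\Gamma$ and is a submersion to $\mathbb R^q$ along $\Gamma$.

Such a sheet is semialgebraic and analytic. The derivative $\partial_w\tau$ is injective along $\Gamma$. Thus the kernel of $d\tau$ is $T\Gamma$ even on $M\times W(\mathbb C)$. Consequently every $C^1$ function on $M\times W(\mathbb C)$ that vanishes on $\Gamma$ is $O(|\tau|)$ near $\Gamma$. Put $\operatorname{ind}\Gamma=\operatorname{ind}(\tau,\Gamma)$.

A *framed scheme* $(C,\theta)$ is a closed subscheme of $\operatorname{Spec}\mathcal R[W]$, finite over $\mathcal R$, together with $\theta_1,\dots,\theta_q\in I_C$ generating $I_C/I_C^2$.

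The set $|C|$ is compact and has finite fibres over $M$. By Nakayama's lemma, $\theta$ generates $I_C$ on a Zariski neighbourhood of $C$. So elements of $I_C$ are $O(|\theta|)$ near $|C|$. Put $\operatorname{ind}C=\operatorname{ind}(\theta,|C|)$. A linear homotopy shows that this depends only on $\theta$ modulo $I_C^2$.

Choose general real linear forms $\ell_1,\dots,\ell_q$ on $\mathbb A^N$. They have no common zero at infinity on the projective closure of $W$. No $q-1$ of them have a common zero at infinity on the closure of $H$.

An element of $\mathcal S[W]$ is *$i$-monic of degree $d\geq1$* if it has the form
$$\delta\ell_i^d+(\text{terms of degree}<d),\qquad\delta\in\mathbb R\setminus0.$$
A system $s=(s_1,\dots,s_q)$ is *monic* if each $s_i$ is $i$-monic.

**Lemma 3.1.** *Let $s$ be monic.*

*(a) Its zero set in $M\times W(\mathbb C)$ is compact. So is the common zero set in $P$ of any $q-1$ of its components. These sets stay bounded when the lower coefficients vary in a bounded family.*

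*(b) If $s\in\mathcal R[W]^q$, then $W_s$ is finite over $\mathcal R$.*

*(c) The index of $s$ at its entire zero set restricts to zero on $P$.*

*Proof.* There is $\epsilon>0$ such that $\max_i|\ell_i(w)|\ge\epsilon|w|$ for large $w\in W(\mathbb C)$. On $H(\mathbb C)$ this holds with any one index omitted. For an index attaining the maximum, the leading term of $s_i$ dominates. This proves (a).

The homogenized equations have no zeros at infinity. So $W_s$ is both affine and proper over $\mathcal R$, which proves (b).

By (a), we may deform $s$ linearly to $(\delta_i\ell_i^{d_i}-b_i)_i$ without changing its total index. For general $b\in\mathbb R^q$ this system has no zero on $H(\mathbb C)$, because $\dim H<q$. This proves (c). ∎

Given a framed scheme $(C,\theta)$, finiteness provides monic polynomials $\kappa_i\in\mathcal R[t]$ of positive degree with $\kappa_i(\ell_i)\in I_C$. For large $e$, the system $s_i=\theta_i+\kappa_i(\ell_i)^e$ is monic and congruent to $\theta$ modulo $I_C^2$. For any monic $s\in\mathcal R[W]^q$ satisfying this congruence, Nakayama's lemma and Lemma 3.1 give a framed scheme $(C',s)$ with
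$$W_s=C\sqcup C',\qquad(\operatorname{ind}C+\operatorname{ind}C')|_P=0.\tag{3.1}$$

### 3.2. The main construction

**Proposition 3.2.** *Let $(\Gamma,\tau)$ be a framed sheet and $(C,\theta)$ a framed scheme. Assume that*
$$\Gamma\cap|C|=\varnothing,\qquad(\operatorname{ind}\Gamma+\operatorname{ind}C)|_P=0.$$
*Then there are a monic $s\in\mathcal R[W]^q$, an open and closed subscheme $T\subset W_s$, and a framed sheet $(\Gamma',s)$ arbitrarily $C^\nu$ close to $\Gamma$, such that*
$$|T|\cap P\subset\Gamma'\subset|T|.$$

*Proof.* **Step 1: initial equations.** The sheet $\Gamma$ is a graph over a compact Nash submanifold $Z\subset M$. Using a tubular neighbourhood and cutoff functions, extend its graphing map to $\gamma\in\mathcal S^N$, and choose $z\in\mathcal S$ with zero set $Z$. In $\mathcal S[W]$ put
$$I_\Gamma=(z,w_1-\gamma_1,\dots,w_N-\gamma_N),\qquad J=I_\Gamma I_C.$$
The zero set of $J$ is $K=\Gamma\cup|C|$. Choose finitely many generators $g_\alpha$ of $J^2$, and put $|g|=\sum|g_\alpha|$. Let $D=2n+1+\max_\alpha\deg g_\alpha$.

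The quotient of $\mathcal S[W]$ by $I_\Gamma+I_C\mathcal S[W]$ is a quotient of $\mathcal S$ by finitely many functions without a common zero. It vanishes, since their sum of squares is a unit. The Chinese remainder theorem therefore gives $s^0\in\mathcal S[W]^q$ with
$$s^0\equiv\tau\pmod{I_\Gamma^2},\qquad s^0\equiv\theta\pmod{I_C^2\mathcal S[W]}.$$
The element
$$\mu_i=(\ell_i-\ell_i(\gamma))\,\kappa_i(\ell_i)\in J$$
is $i$-monic. Adding a high power of $\mu_i$ to $s_i^0$, we may assume that $s^0$ is monic with all degrees greater than $D$.

Near $K$, the only zeros of $s^0$ are the points of $K$, and
$$|g|=O(|s^0|^2).\tag{3.2}$$
Moreover, $\operatorname{ind}(s^0,K)=\operatorname{ind}\Gamma+\operatorname{ind}C$.

**Step 2: removing zeros continuously.** Let $K'$ be the compact set of zeros of $s^0$ in $P\setminus K$. By the hypothesis and Lemma 3.1(c), its index vanishes in $\pi_c^{q\rho}(P)$.

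The set $K\cap P$ is a finite $C_2$-complex of dimension at most $n<q-1$. Hence $\pi^{q\rho-1}(K\cap P)=0$. By the exact sequence of the pair, the index of $K'$ already vanishes in $\pi_c^{q\rho}(P\setminus K)$. Compactly supported cohomology is a colimit over relatively compact open sets. So the index vanishes in $\pi_c^{q\rho}(O)$ for some invariant semialgebraic open $O\supset K'$ that is relatively compact in $P\setminus K$.

Up to sign, this index is the coboundary of the stable class of
$$s^0/|s^0|:\partial O\to S(\mathbb C^q)=S^{q\rho-1}.$$
That stable class therefore extends over $\overline O$.

The equivariant suspension theorem [A, §3] says that $S^{q\rho-1}\to\Omega^\infty\Sigma^\infty S^{q\rho-1}$ is $(4q-3)$-connected on underlying spaces and $(2q-3)$-connected on fixed points. The pair $(\overline O,\partial O)$ is a finite $C_2$-CW pair, and
$$\dim\overline O\le n+2q-2<4q-3,\qquad\dim\overline O^{\,C_2}\le n+q-1<2q-3.$$
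Thus stable and unstable homotopy classes of maps to this sphere agree, both on $\overline O$ and on $\partial O$. It follows that $s^0|_{\partial O}$ extends equivariantly over $\overline O$ without zeros.

We obtain a continuous equivariant map $\varphi:P\to\mathbb C^q$ with zero set $K\cap P$, equal to $s^0$ outside a compact subset of $P\setminus K$. Write
$$\varphi=s^0+\sum_\alpha g_\alpha\xi_\alpha,\tag{3.3}$$
where $\xi_\alpha=\overline{g_\alpha}(\varphi-s^0)/\sum_\beta|g_\beta|^2$, extended by zero near $K$. The maps $\xi_\alpha:P\to\mathbb C^q$ are continuous, equivariant and compactly supported.

**Step 3: making the equations polynomial in $w$.** Suppose that a map of the form (3.3), with continuous $\xi_\alpha$, has zero set $K\cap P$. On each compact subset of $P$ it satisfies
$$|\varphi|\ge\epsilon|g|\tag{3.4}$$
for some $\epsilon>0$. Near $K$ this follows from (3.2), and elsewhere from compactness. So small uniform changes of the $\xi_\alpha$ create no new zeros in a given compact set.

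Call an expression (3.3) *good* if:

- the $\xi_\alpha$ are continuous, equivariant and semialgebraic;
- outside a compact set, each $\varphi_i$ agrees with an $i$-monic element of degree greater than $D$;
- the zero set of $\varphi$ is $K\cap P$.

Approximate the $\xi_\alpha$ of Step 2 by equivariant semialgebraic maps supported in a fixed compact set. By (3.4), this gives a good expression. We now treat $i=1,\dots,q$ in turn, replacing $\varphi_i$ by an element of $\mathcal S[W]$ while keeping the expression good.

*(a) Making the other equations have finite fibres.* Let $\mathcal B$ be the finite-dimensional space of tuples $b=(b_\alpha)$, where each $b_\alpha$ is a $q$-tuple of real polynomials in $w$ of degree at most $2n+1$. Put
$$\varphi^b=\varphi+\sum g_\alpha b_\alpha.$$
For small $b$ this is good, by Lemma 3.1(a), the choice of $D$, and (3.4). We claim that, for general $b$, the compact set
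$$\Xi^b=\{\varphi_j^b=0\text{ for all }j\ne i\}\subset P$$
has finite fibres over $M$.

Consider the semialgebraic set $\mathcal I$ of tuples $(b,x,w^0,\dots,w^n)$ such that each $(x,w^l)$ lies in $\Xi^b\setminus K$, and the conjugation orbits of the $w^l$ are distinct. Real polynomials of degree at most $2n+1$ interpolate arbitrary equivariant data on $n+1$ orbits. At each point outside $K$, some $g_\alpha$ is nonzero. Hence, for fixed $x,w^0,\dots,w^n$, the equations impose independent real affine conditions on $b$. There are $q-1$ conditions for each real $w^l$, and $2(q-1)$ for each nonreal one.

These numbers are at least $\dim H(\mathbb R)$ and $\dim_{\mathbb R}H(\mathbb C)$, respectively. Therefore
$$\dim\mathcal I\le\dim\mathcal B+n.$$
If a fibre of $\Xi^b\to M$ is infinite, it has positive dimension, also after removing its finitely many points in $K$. The fibre of $\mathcal I$ over $b$ then has dimension at least $n+1$. Such $b$ lie in a semialgebraic subset of positive codimension in $\mathcal B$, which proves the claim.

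Replace $\varphi$ by $\varphi^b$ for a small general $b$, and write $\Xi=\Xi^b$.

*(b) Replacing the $i$-th equation.* Every continuous equivariant complex function on $\Xi$ is a uniform limit of elements of $\mathcal R[W]$. To see this, interpolate it on the fibre over $x\in M$ by a real polynomial in $w$. Since $\Xi$ is compact, the error is small over a neighbourhood of $x$. Combine finitely many such polynomials using a partition of unity on $M$, and approximate the coefficients by Weierstrass's theorem.

Choose $\eta_\alpha\in\mathcal R[W]$ close to the $i$-th component of $\xi_\alpha$ on $\Xi$, and put
$$\varphi_i'=s_i^0+\sum_\alpha g_\alpha\eta_\alpha+\delta_i\mu_i^{e_i}.$$
Here we first take $e_i\ge2$ large, and then $\delta_i\ne0$ small. Thus $\varphi'_i$ is $i$-monic of degree greater than $D$.

On $\Xi$ we have $|\varphi_i|=|\varphi|\ge\epsilon|g|$. Since $\mu_i^{e_i}\in J^2$, our choices can ensure that $|\varphi_i'-\varphi_i|\le\epsilon|g|/2$ on $\Xi$. All zeros of the new system lie in $\Xi$. So replacing $\varphi_i$ by $\varphi_i'$ keeps the expression good.

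We impose one more lower bound when choosing $e_i$. Consider $s_i^0-\theta_i$, the elements $g_\alpha\eta_\alpha$, and the products of the $g_\alpha$ with monomials of degree at most $2n+1$. All of these are $\mathcal S$-linear combinations of finitely many elements of $I_C^2\subset\mathcal R[W]$. We require the degree of $\mu_i^{e_i}$ to exceed the degrees of those elements and of $\theta_i$.

After all $q$ rounds, $\varphi$ is the restriction of a monic system $\tilde s\equiv s^0\pmod{J^2}$. By the last requirement, its components have the form
$$\tilde s_i=\theta_i+\delta_i\bigl(\ell_i\kappa_i(\ell_i)\bigr)^{e_i}+\sum_jc_{ij}G_{ij},\qquad c_{ij}\in\mathcal S,\quad G_{ij}\in I_C^2,\tag{3.5}$$
where the middle term has larger degree than all the others. The zero set of $\tilde s$ in $P$ is $K\cap P$.

**Step 4: making the coefficients regular.** Approximate the $c_{ij}$ in (3.5) by elements of $\mathcal R$ in the $C^\nu$ topology. This gives a monic $s\in\mathcal R[W]^q$ with $s\equiv\theta\pmod{I_C^2}$. Write $W_s=C\sqcup T$ as in (3.1).

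By Lemma 3.1(a), the zeros of $s$ remain in a fixed compact set. So, for close approximations, its zeros in $P$ lie in any prescribed neighbourhood of $K$.

Near $|C|$ we have $s=\theta+O(|\theta|^2)$, uniformly in the approximation. Hence $s$ has no zeros other than $|C|$ in a fixed neighbourhood of $|C|$.

Along $\Gamma$, the systems $\tilde s$ and $\tau$ have the same values and first derivatives. By the implicit function theorem, the real zeros of $s$ in a fixed neighbourhood of $\Gamma$ form a framed sheet $\Gamma'$ that is $C^\nu$ close to $\Gamma$.

It remains to exclude nonreal zeros near $\Gamma$. Cover $\Gamma$ by finitely many product neighbourhoods $O_1\times O_2$, where $O_2\subset W(\mathbb C)$ is a conjugation-invariant coordinate ball and $\partial_w\tilde s$ is close to a fixed injective linear map. For close approximations, $s(x,\cdot)$ is injective on $O_2$ for every $x\in O_1$. Since $s(x,w)=0$ implies $s(x,\bar w)=0$, all zeros there are real.

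Thus $|T|\cap P\subset\Gamma'\subset|T|$. ∎

## 4. From cobordism to equations

We use the theorem of Kollár and Voisin [KV, Theorem 1.6]:

> The Chow groups of a smooth projective variety over a field of characteristic zero are generated by pushforwards of products of divisor classes under flat morphisms from smooth projective varieties.

For a related application to algebraic cobordism, see [Hu].

**Lemma 4.1.** *Let $0\le c\le n$. Every class in $\Omega^{m+c}(X\times Y)$ has the form $[A]-[B]$, where $A$ and $B$ are smooth of pure dimension $n-c$ and finite over $X$. They may be disconnected or empty.*

*Proof.* By [KV], the equality $\Omega^*\otimes_{\mathbb L}\mathbb Z=CH^*$, and induction on the dimension of a class, $\Omega^*(X\times Y)$ is generated over $\mathbb L$ by classes
$$\pi_*\bigl(c_1(L_1)\cdots c_1(L_k)\bigr).\tag{4.1}$$
Here $\pi:V\to X\times Y$ is flat, $V$ is smooth, irreducible and projective, and the $L_i$ are line bundles. Multiplying $V$ by a smooth projective variety preserves flatness. So the classes (4.1) generate additively.

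For line bundles $L,L'$ on $V$ and $d>\dim V$, we have
$$\sum_{j=0}^d(-1)^j\binom dj\,c_1(L\otimes L'^{\,j})=0.\tag{4.2}$$
Indeed, by the formal group law, $c_1(L\otimes L'^{\,j})$ is a universal power series over $\mathbb L$ in $x=c_1(L)$ and $y=c_1(L')$. Over $\mathbb L\otimes\mathbb Q$ this series is $\exp(\log x+j\log y)$. Its terms of degree less than $d$ in $x,y$ are polynomials of degree less than $d$ in $j$. Their $d$-th differences vanish, also integrally, since $\mathbb L$ is torsion-free. The remaining terms vanish on $V$ for dimension reasons.

Take $L'$ sufficiently ample in (4.2). We may then assume that each $L_i$ in (4.1) is very ample, and that any $n+1$ distinct geometric points impose independent conditions on its sections.

For a class of dimension $n-c$, the fibres of $V\to X$ have dimension $k-c\le k$. Cut $V$ successively by general real sections of $L_1,\dots,L_k$. At each stage, vanishing on a positive-dimensional component of a given geometric fibre imposes at least $n+1$ conditions. As $\dim X=n$, a general section vanishes on no such component. The final intersection is therefore finite over $X$. It is smooth by Bertini's theorem, and it represents (4.1). ∎

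**Proposition 4.2.** *Let $\Gamma_0\subset M\times Y(\mathbb R)$ be a sheet of codimension $m+c$ whose class is algebraic. Let $H_Y\subset Y$ be closed, with $\dim H_Y<m+c$.*

*Then there is a smooth morphism $p:W\to Y$, with $W$ affine of pure dimension, with the following property. For $H=p^{-1}(H_Y)$ and $q=\dim W+c$, there are $s,T,\Gamma'$ as in the conclusion of Proposition 3.2, with $(\mathrm{id}\times p)(\Gamma')$ arbitrarily $C^\nu$ close to $\Gamma_0$.*

*Proof.* **Choice of $W$.** Put $e=n+5$. Let $G$ be the Grassmannian of rank $e$ quotients of $\mathcal O^{2e}$, with universal quotient bundle $Q$. By Jouanolou's trick there is an affine variety $W_0\to Y\times G$ that is a torsor under a vector bundle. Choose a vector bundle $F$ on $W_0$ such that $TW_0\oplus Q\oplus F$ is trivial. Set
$$W=\operatorname{Tot}(F)\times\mathbb A^j,$$
where $j$ will be large. Then $TW\oplus Q$ is trivial, and $W(\mathbb C)\to(Y\times G)(\mathbb C)$ is an equivariant homotopy equivalence. The numerical assumptions of §3 hold.

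Consider the Hurewicz map followed by integration along $p$:
$$\Theta:\pi_c^{q\rho}(M\times W(\mathbb C))\longrightarrow E_c^q(M\times W(\mathbb C))\xrightarrow{\ p_*\ }E^{m+c}(M\times Y(\mathbb C)).$$
We claim that $\Theta$ is an isomorphism.

The manifold $W(\mathbb C)$ is the interior of a compact $C_2$-manifold with boundary. By equivariant Atiyah duality [LMS, III.5], its one-point compactification is dual to the Thom spectrum of $-TW=Q-(\dim W+e)\rho$. Use this duality on the source of $\Theta$, and Poincaré duality for $Y(\mathbb C)$ on its target. Then $\Theta$ becomes the map
$$[M_+,\Sigma^{c\rho}Y(\mathbb C)_+\wedge\Sigma^{-e\rho}\mathrm{Th}(Q)]^{C_2}\longrightarrow[M_+,\Sigma^{c\rho}Y(\mathbb C)_+\wedge M\mathbb R]^{C_2}$$
induced by the Thom class of $Q$ over $G(\mathbb C)$.

The maps $G(\mathbb C)\to BU$ and $G(\mathbb R)\to BO$ are $e$-connected. So the cofibre of $\Sigma^{-e\rho}\mathrm{Th}(Q)\to M\mathbb R$ has $e$-connected underlying spectrum and $e$-connected geometric fixed points. This persists after smashing with $\Sigma^{c\rho}Y(\mathbb C)_+$. By the isotropy separation sequence, the fixed points of the resulting spectrum are $e$-connected as well. Since $M$ has trivial action and dimension $n<e$, the claim follows.

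**Framing the algebraic representatives.** By Lemma 4.1, $[\Gamma_0]$ is the image of a difference $[A]-[B]$. Fix an affine open $U\supset M$. The preimage $A_U$ is smooth and affine, of dimension at most $n$.

By Serre's splitting theorem, the virtual bundle $TU|_{A_U}-TA_U$ is stably equivalent to a vector bundle of rank $e$. That bundle is generated by $2e$ general sections, so it is the pullback of $Q$ under a map $A_U\to G$. Since $A_U$ is affine, the resulting map to $Y\times G$ lifts to $W_0$, and hence to $\operatorname{Tot}(F)$. Embed $A_U$ in $\mathbb A^j$.

We obtain a closed embedding $A_U\subset U\times W$ whose normal bundle is stably trivial. After increasing $j$, it is trivial. A trivialization makes the base change of $A_U$ to $\mathcal R$ a framed scheme. The Hurewicz image of its index is the restriction of the Thom class of this embedding. Thus $\Theta(\operatorname{ind}A)$ is the image of $[A]$. Do the same for $B$.

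**Framing the sheet.** Let $Z\subset M$ be the projection of $\Gamma_0$. Classify its stable normal bundle by a smooth map $Z\to G(\mathbb R)$, and lift the resulting map $Z\to(Y\times G)(\mathbb R)$ to $W(\mathbb R)$. The graph of the lift has stably trivial normal bundle, which is trivial for large $j$.

Choose $q$ smooth functions that cut out this graph transversally in a neighbourhood, and approximate them by elements of $\mathcal R[W]$. We obtain a framed sheet $(\Gamma,\tau)$ whose image in $M\times Y(\mathbb R)$ is arbitrarily close to $\Gamma_0$. The Hurewicz image of $\operatorname{ind}\Gamma$ is $[\Gamma]$. By (2.1), $\Theta(\operatorname{ind}\Gamma)=[\Gamma_0]$.

**Conclusion.** Since $\Theta$ is injective,
$$\operatorname{ind}\Gamma+\operatorname{ind}B=\operatorname{ind}A.$$
Applying (3.1) to $A$ gives a framed scheme $A'$ with
$$(\operatorname{ind}\Gamma+\operatorname{ind}B+\operatorname{ind}A')|_{M\times H(\mathbb C)}=0.$$

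Replace $(W,H,q)$ by $(W\times\mathbb A^1,H\times\mathbb A^1,q+1)$. Place $\Gamma,B,A'$ at the values $0,1,2$ of the new coordinate $t$, and append $t,t-1,t-2$ to their respective framings. This suspends all three indices, so the relation persists. The three objects are now disjoint. By the Chinese remainder theorem, $C=B\sqcup A'$ is a framed scheme. Proposition 3.2 applies. ∎

## 5. Proofs of Theorems B and C

Since $\nu$ is arbitrary, it suffices to construct $C^\nu$ approximations.

### Proof of Theorem C

Suppose that $Z'$ is a nonsingular algebraic subset close to $Z$. Then $[Z]=[Z']$. The Zariski closure of $Z'$ is smooth in some Zariski open $U\supset M$, and its class in $\Omega^c(U)$ maps to $[Z']$ by §2.2. So $[Z]$ is algebraic.

Conversely, apply Proposition 4.2 with $Y=H_Y=\operatorname{Spec}\mathbb R$, which is allowed because $c\ge1$. Then $H=W$, so $|T|=\Gamma'$. Since $\partial_ws$ is injective along $\Gamma'$, the fibre of $T$ over each maximal ideal of $\mathcal R$ is either empty or one reduced real point. By Nakayama's lemma, the finite homomorphism $\mathcal R\to\mathcal O(T)$ is surjective.

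Thus $T$ is a closed subscheme of $\operatorname{Spec}\mathcal R$. Its real locus is the projection $Z'$ of $\Gamma'$. By the Jacobian criterion, $T$ is nonsingular of dimension $n-c$ at these points. So $Z'$ is a nonsingular algebraic subset of $M$, and it is $C^\nu$ close to $Z$. ∎

### Proof of Theorem B

Clearly (1) implies (2). A regular map extends to a morphism $U\to Y$ with $U\supset M$, and its graph defines a class in $\Omega^m(U\times Y)$. So (2) implies (3). Assume (3); we may suppose that $m\ge1$.

Embed $Y$ in a projective space with coordinates $y_i$. Since $Y$ is rational, there is a form $h_0$ of even degree $2d>0$ such that $Y_0=\{h_0\ne0\}$ is nonempty and admits an open immersion $\chi:Y_0\to\mathbb A^m$. The affine open set $Y'=\{\sum y_i^2\ne0\}$ contains $Y(\mathbb R)$. Put
$$h=h_0\Big/\Big(\sum y_i^2\Big)^d.$$
Then $h$ is regular on $Y'$, and $h^{-1}$ is regular on $Y_0$.

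**Lemma 5.1.** *For large $k$, the rational map*
$$\psi(y,z)=\chi^{-1}\bigl(\chi(y)+h(y)^kz\bigr)$$
*is defined on a Zariski neighbourhood of $Y'\times\{0\}$ in $Y'\times\mathbb A^m$, and $\psi(y,0)=y$.*

*Proof.* The affine open set $\chi(Y'\cap Y_0)\subset\mathbb A^m$ has the form $\{\Delta\ne0\}$. Choose algebra generators $u$ of $\mathcal O(Y')$. After replacing $\Delta$ by a power, write $u=P_u(\chi)/\Delta(\chi)$ with $P_u$ a polynomial.

For any polynomial $P$, Taylor's formula shows that
$$\frac{P(\chi+h^kz)-P(\chi)}{\Delta(\chi)}$$
is a polynomial in $h^kz$ without constant term. Its coefficients lie in $\mathcal O(Y')[1/h]$ and do not depend on $k$. For large $k$ it therefore lies in the ideal $(z)\subset\mathcal O(Y')[z]$.

Apply this to $\Delta$ and to each $P_u$. We get $u\circ\psi=(u+b_u)/(1+b)$ with $b_u,b\in(z)$. ∎

Fix such a $k$. Choose $k'\geq0$ such that $h^{k'}\chi$ is regular on $Y'$, and put $l=k+k'$.

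Perturb $f$ so that $f(x_0)\in Y_0$ for some $x_0\in M$. Apply Proposition 4.2 to its graph, with $c=0$ and $H_Y=Y\setminus Y_0$. The sheet $\Gamma'$ is the graph of a smooth map $\gamma':M\to W(\mathbb R)$. The map $f_1=p\circ\gamma'$ is $C^\nu$ close to $f$, and we may assume that $f_1(x_0)\in Y_0$.

The scheme $T$ is finite over $\mathcal R$. It is also flat, because it is locally cut out by $q$ equations in a smooth scheme of relative dimension $q$. So $\mathcal O(T)$ is a finite projective $\mathcal R$-module, and it defines a smooth bundle $\mathcal A$ of finite-dimensional real algebras over $M$. Each $\gamma'(x)$ is a reduced point of its fibre. Evaluation at these points splits off a factor, smoothly in $x$:
$$\mathcal A=\mathbb R\times\mathcal A''.$$
Every complex point of $\operatorname{Spec}\mathcal A''_x$ lies outside $H$. Hence the pullbacks under $p$ of $h^{-1}$ and of the components of $\chi$ define smooth sections of $\mathcal A''$ over all of $M$.

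By Weierstrass's theorem, regular sections of $\mathcal A$ are dense among smooth sections. Choose $\lambda=(\lambda_1,\lambda'')\in\mathcal O(T)$ that is $C^\infty$ close to the idempotent $(1,0)$. Using the trace from $T$ to $\operatorname{Spec}\mathcal R$, define
$$F=\frac{\operatorname{Tr}(\lambda\,h^{-l}\chi)}{\operatorname{Tr}(\lambda\,h^{-l})}.$$
The points of $T$ lying over $H$ have closed image in $\operatorname{Spec}\mathcal R$, and this image misses $x_0$. So the numerator and denominator are rational functions on $X$.

At a real point $x$ outside that image, put $y=f_1(x)$. The numerator and denominator equal
$$\lambda_1h(y)^{-l}\chi(y)+\varepsilon_1\qquad\text{and}\qquad\lambda_1h(y)^{-l}+\varepsilon_0.$$
Here $\varepsilon_1$ and $\varepsilon_0$ are the traces on $\mathcal A''$. They are smooth on all of $M$, and they tend to zero in $C^\infty$ as $\lambda''\to0$. In particular the denominator is not identically zero. On a dense open subset of $M$ we obtain
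$$F(x)=\chi(y)+h(y)^kz(x),\qquad z(x)=\frac{h(y)^{k'}\varepsilon_1-\varepsilon_0\,(h^{k'}\chi)(y)}{\lambda_1+h(y)^l\varepsilon_0}.$$
The function $z$ is smooth on all of $M$ and arbitrarily $C^\infty$ small. By Lemma 5.1,
$$g(x)=\psi\bigl(f_1(x),z(x)\bigr)$$
is a smooth map close to $f_1$. It agrees with the rational map $\chi^{-1}\circ F$ on a dense open set.

Finally, a rational function $u/v$ that extends smoothly over $M$ is regular. Indeed, Taylor expansion at $x\in M$ shows that $v$ divides $u$ in $\widehat{\mathcal O}_{X,x}$, and hence in $\mathcal O_{X,x}$ by faithful flatness. Applied to the coordinates of $g$ in the affine variety $Y'$, this shows that $g$ is regular. ∎

## 6. The obstruction vanishes for spheres

For $s\ge0$, put
$$\Pi_s=\bigoplus_{d\in\mathbb Z}\pi^{C_2}_{s+d\rho}M\mathbb R.$$
The inclusion $S^0\to S^\sigma$ defines $a\in\pi^{C_2}_{1-\rho}M\mathbb R\subset\Pi_1$. For $s\geq1$, the cofibre sequence $C_{2+}\to S^0\to S^\sigma$ gives an exact sequence
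$$\Pi_{s-1}\xrightarrow{\ a\ }\Pi_s\xrightarrow{\ \mathrm{res}\ }\pi_*MU=\mathbb L.\tag{6.1}$$

Put $I_0=0$ and $I_t=(v_0,\dots,v_{t-1})\subset\mathbb L$, where $v_0=2$. These are the usual invariant ideals at the prime $2$ [La]. For $i\ge1$, one may take as $v_i$ any class of complex dimension $d=2^i-1$ whose Chern numbers are all even and whose Milnor number $s_d$ is $2$ modulo $4$. The ideals do not depend on these choices. In these dimensions $s_d$ is even on all of $\mathbb L$.

We use the computation of Araki and Hu–Kriz ([HK]; see also [GM, Appendix A]). It gives $\Pi_0=\mathbb L$. It also shows that, localized at $2$, the $RO(C_2)$-graded coefficient ring of $M\mathbb R$ is generated over $\mathbb L_{(2)}$ by $a$ and by classes
$$\bar v_i\,u^{2^il}\qquad(i\ge0,\ l\in\mathbb Z).$$
Here $\bar v_i$ has degree $(2^i-1)\rho$, the symbol $u$ has degree $2-2\sigma$, and the displayed class restricts to an element of $I_{i+1}\mathbb L_{(2)}$.

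**Lemma 6.1.** *If $s$ is odd, then $\mathrm{res}(\Pi_s)=0$. If $j>0$ is $2^t$ times an odd number, then $\mathrm{res}(\Pi_{2j})\subset I_t$.*

*Proof.* The first assertion holds because $\pi_*MU$ is concentrated in even degrees. The second may be checked after localizing at $2$. Multiples of $a$ restrict to zero. A monomial in $\Pi_{2j}$ that does not involve $a$ has total $u$-exponent $j/2$. For $t=0$ there is no such monomial. For $t>0$ the exponent is not divisible by $2^t$, so some factor $\bar v_iu^{2^il}$ has $i<t$. ∎

Next we construct geometric elements of $\Pi_{2j}$. Let $V$ be a smooth projective variety. Let $\Lambda\subset\mathcal O_V^{2j}$ be a *Lagrangian* subbundle, that is, a subbundle of rank $j$ on which $\sum x_i^2$ vanishes. Put $N=\mathcal O_V^{2j}/\Lambda$.

No nonzero real vector is isotropic. So $V(\mathbb C)\times\mathbb R^{2j}\to N(\mathbb C)$ is an equivariant isomorphism of real vector bundles, with trivial action on $\mathbb R^{2j}$. The Thom class of $N$ thus lies in $\widetilde E^j(S^{2j}\wedge V(\mathbb C)_+)$. Integrating over $V(\mathbb C)$ gives
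$$\beta(V,\Lambda)\in\Pi_{2j}.$$
Its restriction to $\mathbb L$ is, up to sign, the bordism class of $V(\mathbb C)$ with the stable complex tangent structure $TV-N$.

**Lemma 6.2.** *If $j>0$ is $2^t$ times an odd number, then the ideal generated by the classes $\mathrm{res}\,\beta(V,\Lambda)$ contains $I_t$.*

*Proof.* We realize a choice of $v_i$ for each $i<t$.

For $i=0$, take $V=\operatorname{Spec}\mathbb C$ and any Lagrangian subspace. The two points of $V(\mathbb C)$ give conjugate complex structures on $\mathbb R^{2j}$. Their orientations agree because $j$ is even, so the restriction is $\pm2$.

For $i\ge1$, put $d=2^i-1$, and let $V_0\subset\mathbb P^{d+1}$ be the quadric $\sum x_l^2=0$. Over $\mathbb R(V_0)$, the sum of $2^{i+1}$ squares is an isotropic Pfister form, and hence is hyperbolic. A Lagrangian subspace defines a rational map from $V_0$ to a Grassmannian. Resolving it gives a birational morphism $V\to V_0$, with $V$ smooth and projective, and a Lagrangian $\Lambda_0\subset\mathcal O_V^{2^{i+1}}$. Let $\Lambda$ be the direct sum of $j/2^i$ copies of $\Lambda_0$. This number of copies is even.

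Since $V(\mathbb R)$ is empty, all zero-cycles on $V$ have even degree. So all Chern numbers of $TV-N$ are even. By additivity of $s_d$, we also have $s_d(N)\equiv0\pmod4$. For the quadric,
$$s_d(TV_0)=2(d+2-2^d)\equiv2\pmod4.$$

It remains to see that $s_d(TV)\equiv s_d(TV_0)\pmod4$, which is a case of Rost's degree formula. The class $[V\to V_0]-1$ vanishes in $CH^*(V_0)$. So in $\mathbb L$ we have $[V]-[V_0]=\sum x_\alpha[V_\alpha]$, where the $x_\alpha$ have positive dimension and the $V_\alpha$ map to $V_0$. If $\dim V_\alpha>0$, the term is decomposable and its Milnor number is zero. If $\dim V_\alpha=0$, then $[V_\alpha]$ and $s_d(x_\alpha)$ are both even.

Hence $s_d(TV-N)\equiv2\pmod4$, as required. ∎

**Corollary 6.3.** *The ring $\bigoplus_{s\ge0}\Pi_s$ is generated by $\mathbb L$, $a$, and the classes $\beta(V,\Lambda)$.*

*Proof.* Let $\beta\in\Pi_s$ with $s>0$. By Lemmas 6.1 and 6.2, we can subtract an $\mathbb L$-linear combination of classes $\beta(V,\Lambda)$ so that the restriction becomes zero. By (6.1), the remainder lies in $a\Pi_{s-1}$. Now use induction on $s$. ∎

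Let $\mathbf S^k\subset\mathbb A^{k+1}$ be the variety $\sum x_i^2=1$, whose real locus is $S^k$. Fix a smooth projective variety $Y$, and put
$$\mathcal E_k=\widetilde E^*(S^k\wedge Y(\mathbb C)_+).$$
This is the subgroup of $E^*(S^k\times Y(\mathbb C))$ of classes that vanish over the base point of $S^k$. There are products $\Pi_s\otimes\mathcal E_k\to\mathcal E_{k+s}$. Let $\mathcal E_k^{\rm alg}\subset\mathcal E_k$ consist of the classes that come from $\Omega^*(\mathbf S^k\times Y)$.

**Proposition 6.4.** *For all $s\ge0$ and $k\geq1$, we have $\Pi_s\cdot\mathcal E_k^{\rm alg}\subset\mathcal E_{k+s}^{\rm alg}$.*

*Proof.* It suffices to check the generators in Corollary 6.3. The assertion is clear for $\mathbb L$. Let $\zeta\in\Omega^*(\mathbf S^k\times Y)$ represent $\zeta_0\in\mathcal E_k^{\rm alg}$. We use the fact that the collapse for the standard inclusion $S^k\subset S^{k+s}$ gives a composite
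$$S^{k+s}\to S^k_+\wedge S^s\to S^k\wedge S^s\tag{6.2}$$
of degree $\pm1$.

*Multiplication by $a$.* Push $\zeta$ forward along the equator $\mathbf S^k\times Y\subset\mathbf S^{k+1}\times Y$. The last coordinate trivializes the normal bundle, and it takes real values on $S^{k+1}$. So the Thom class restricts to the class of $S^1\subset S^\rho$, which is $a$. By (6.2), the pushforward represents $\pm a\zeta_0$.

*Multiplication by $\beta(V,\Lambda)$.* Write points of $\mathbf S^{k+2j}$ as $(x,x')\in\mathbb A^{k+1}\times\mathbb A^{2j}$, and put
$$D=\{(x,x',v)\in\mathbf S^{k+2j}\times V:\ x'\in\Lambda_v\}.$$
On $D$ we have $x'\cdot x'=0$, so $D=\mathbf S^k\times\operatorname{Tot}(\Lambda)$. Pull $\zeta$ back to $D\times Y$, and push it forward along the projective morphism $D\times Y\to\mathbf S^{k+2j}\times Y$.

The variety $D$ is the transverse zero locus of the section $x'\bmod\Lambda$ of $N$. On $S^{k+2j}\times V(\mathbb C)$, this section is the real vector $x'$, under the isomorphism $\mathbb R^{2j}\cong N_v$. Its restriction is therefore again transverse to zero, with zero set $S^k\times V(\mathbb C)$.

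By transverse base change, the class we have constructed restricts to the following one: multiply $\zeta_0$ by the Thom class of $N$, integrate over $V(\mathbb C)$, and pull back along (6.2). This is $\pm\beta(V,\Lambda)\zeta_0$. ∎

### Proof of Theorem A

Let $X$ and $Y$ be the projective closures of $\mathbf S^n$ and $\mathbf S^k$. They are smooth quadrics with real loci $S^n$ and $S^k$, and $Y$ is rational by stereographic projection. Let $f:S^n\to S^k$ be smooth. By Theorem B, it suffices to show that $[\Gamma_f]$ is algebraic. This depends only on the homotopy class of $f$. It is clear for constant maps, so we may assume that $n\ge k$ and that $f$ preserves base points.

The identity of $S^k$ and the constant map to the base point are regular. Hence
$$\delta=[\Gamma_{\rm id}]-[\Gamma_{\rm const}]\in\mathcal E_k^{\rm alg}.$$
Let $\beta\in\pi^{C_2}_{n-k}M\mathbb R\subset\Pi_{n-k}$ be the Hurewicz image of the stable class of $f$. Pullback by $f$ from $\mathcal E_k$ to $\mathcal E_n$ is multiplication by $\beta$, up to the usual sign. Therefore, in $E^k(S^n\times Y(\mathbb C))$,
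$$[\Gamma_f]=[\Gamma_{\rm const}]+(f\times\mathrm{id})^*\delta=[\Gamma_{\rm const}]\pm\beta\delta.$$
This class is algebraic by Proposition 6.4. ∎
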